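\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}
\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BW}{\mathbb W}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CY}{\mathcal Y}
\newcommand{\sK}{\mathsf K}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ad}{\mathrm{ad}}
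\newcommand{\red}{\mathrm{red}}

\begin{document}

\title{Homological stability for rational curves on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a complex Fano manifold of Picard rank one. We determine when the spaces of based rational curves on $Y$ have the integral homology of the double loop space of $Y$, in a range that tends to infinity with the degree. This happens if and only if the free curves in each class of large degree form an irreducible family, and if and only if $Y$ has none of the accumulating covers that occur in Manin's conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\ssec{Algebraic maps and continuous maps}

\sssec{}
Let $X$ be a complete curve and $G$ a simply connected semisimple group. Gaitsgory \cite{Ga} proved that the rational maps from $X$ to $G$ form a homologically contractible space. From this he recovered the Atiyah--Bott formula, which says that the stack of algebraic maps $X\to BG$ has the cohomology of the space of continuous maps. Over a finite field, the same comparison leads to Weil's conjecture on Tamagawa numbers.

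It is observed in \cite{Ga} that such an agreement cannot be expected of every target. We ask which targets have it, and answer the question when $X=\BP^1$ and the target is a Fano manifold of Picard rank one.

\sssec{}
Let $Y$ be a Fano manifold and $y\in Y$ a very general point. For $\beta\in H_2(Y,\BZ)$, let $M_\beta$ be the variety of maps $f:\BP^1\to Y$ of class $\beta$ with $f(\infty)=y$. It sits inside the corresponding component of the double loop space:
\begin{equation}\label{e:incl}
M_\beta\to\Omega^2_\beta Y.
\end{equation}
For $Y=\BP^n$, Segal \cite{Se} showed that \eqref{e:incl} is an equivalence in a range that grows with the degree. The prediction that other Fano manifolds behave in the same way is known as the Cohen--Jones--Segal conjecture; see \cite{CJS,Ta}. It is to the Manin--Peyre conjecture what the Atiyah--Bott formula is to Weil's.

\sssec{}
The prediction can fail already for $H_0$. On a cubic threefold, the multiple covers of the six lines through $y$ form separate components of $M_\beta$; see \cite[Example 1.1.5]{Be}.

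The universal line over the cubic threefold is an example of an \emph{$a$-cover} in the sense of Lehmann and Tanimoto \cite{LT}. This is a generically finite surjection $\pi:Y'\to Y$ of degree at least $2$, with $Y'$ smooth, projective and connected, whose ramification divisor $K_{Y'}-\pi^*K_Y$ is not big. Such covers give rise to the Zariski dense exceptional sets in Manin's conjecture.

\ssec{The main result}

We show that $a$-covers are the only obstruction, in all homological degrees.

\begin{thm}\label{t:main}
Let $Y$ be a complex Fano manifold of Picard rank one. The following are equivalent.

\noindent{\rm(i)} $Y$ has no $a$-covers.

\noindent{\rm(ii)} For every $\beta$ of large degree, the space of free maps $\BP^1\to Y$ of class $\beta$ is irreducible or empty.

\noindent{\rm(iii)} For every $i$, the map $H_i(M_\beta,\BZ)\to H_i(\Omega^2_\beta Y,\BZ)$ is an isomorphism for all $\beta$ of sufficiently large degree.
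\end{thm}

Thus every irreducibility theorem for rational curves on such a manifold also determines their higher homology in large degree. The irreducibility theorems of \cite{RY}, \cite{Ok} and \cite{JO} give:

\begin{cor}
Assertion {\rm(iii)} holds for a general hypersurface of degree at most $N-2$ in $\BP^N$. It holds for every del Pezzo manifold of Picard rank one and dimension at least $4$, and for every Fano manifold of coindex $3$, Picard rank one and dimension at least $5$.
\end{cor}

We also deduce that the normalized Hodge--Deligne polynomials of the $M_\beta$ converge (Corollary \ref{c:hodge}).

\begin{rem}
The proof gives no explicit stable range, so it does not yield point counts over finite fields. We do not treat homotopy groups or higher Picard rank.
\end{rem}

\ssec{Earlier work}

\sssec{}
Theorems of Segal's type in finite degree have been proved for targets whose rational curves can be written down explicitly. These include flag manifolds \cite{BHMM}, toric varieties \cite{Gu} and, for a cone of classes, quartic del Pezzo surfaces \cite{DLTT}. For hypersurfaces of very low degree there is a related approach through the circle method \cite{BS}.

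\sssec{}
The closest result is due to Beraldo \cite{Be}. For any rationally connected $Y$, he proves that \eqref{e:incl} becomes an equivalence in the colimit under gluing a suitable fixed curve. This does not determine the homology of any single $M_\beta$; it holds, for instance, for the cubic threefold.

Our contribution is that, in the absence of $a$-covers, each homology group of the colimit is reached at a finite stage (Theorem \ref{t:stab}). We use \cite{Be} only to identify the limit. The implication (ii)$\Rightarrow$(i) uses another recent preprint, \cite{Xu}.

\sssec{}
Several of our tools are borrowed. The dimension estimate of Sect.~\ref{ss:large} follows the method of \cite{LRT}. The local models of Sect.~\ref{ss:local} are a form of Drinfeld's \cite{Dr}. Lemma \ref{l:wall} is a Runge-type construction, in the spirit of \cite{Go} and \cite{DGX}. Proposition \ref{p:shed} is a version with prescribed jets of movable bend-and-break, for which see \cite{BLRT} in dimension $3$ and \cite{JO} in coindex $3$.

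\ssec{The idea of the proof}

\sssec{}
We have to show that a cycle of fixed dimension in the space of curves of large degree is homologous to one whose members all carry a small standard bubble.

We degenerate the space of curves by rescaling the source. A weak Lefschetz theorem forces a large and generic bubble to appear in the limit. Perversity of nearby cycles, together with induction on the homological degree, lets us assume that this bubble is constant along the cycle. What remains is a question about one curve: does every curve of large degree deform so as to split off a standard bubble?

\sssec{}
The answer comes from an integrality argument. Rescaling the source turns a component of the space of curves of degree $e$ into a weighted projective variety, whose degree is factorially small in $e$. The denominator of this rational number must therefore be very large, and this forces points with large cyclic stabilizers. These are curves of the form $h(z^\ell)$. Such a curve concentrates along the unit circle, where it is flexible enough to emit a bubble.

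\ssec{Conventions and notation}

\sssec{}
From now on $Y$ is a Fano manifold of Picard rank one and dimension $n\geq1$. Fix a very ample $L_0$ and put $L=K_Y+(n+2)L_0$. The complete system $|L|$ embeds $Y$ in $\BP(V)$, with affine cone $\hat Y\subset V$. Write $-K_Y\equiv rL$. Degrees of curves are taken with respect to $L$.

Fix a countable algebraically closed field $\BC_0\subset\BC$ of definition. A point of $Y$ is \emph{generic} if it lies on no proper subvariety defined over $\BC_0$. Any two generic points are conjugate under $\operatorname{Aut}(\BC/\BC_0)$, and every rational curve through a generic point is free \cite[II.3.11]{Ko1}. The base point $y$ is generic.

\sssec{}
A map $f:\BP^1\to Y$ is \emph{$k$-free} if $f^*T_Y(-k)$ is globally generated. A map from a nodal curve is \emph{unobstructed along} a divisor $A$ if $H^1(f^*T_Y(-A))=0$.

Cohomology has coefficients in a field $\Bbbk$. A constructible complex lies in ${}^pD^{\geq m}$ if its $!$-restriction to every subvariety $W$ lives in degrees $\geq m-\dim W$. An example is the constant sheaf on a smooth variety of dimension $m$.

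\section{Spaces of curves and their stabilization}

\ssec{Curves with prescribed jets}

Let $M_d=M_d(y)$ be the variety of maps of degree $d$ with $f(\infty)=y$. It is smooth of pure dimension $rd$, or empty.

Let $J_k$ be the variety of maps $j:A\to Y$, where $A\subset\BA^1$ is a varying effective divisor of degree $k$. Set
$$M_d(j)=\{f\in M_d:\ f\text{ is $k$-free and }f|_A=j\}.$$
These are the fibers of a smooth morphism to $J_k$, of relative dimension $rd-nk$.

\ssec{Gluing}\label{ss:gluing}

\sssec{}
Consider a family of nodal curves of genus $0$ with real smoothing parameters $t_i\geq0$, marked by a divisor $A$ in the smooth locus. The space of maps unobstructed along $A$ is submersive over the space of pairs $(t,f|_A)$. Hence a family of such maps can be pushed to the region where all $t_i>0$ without changing $f|_A$. The result is unique up to homotopy. In particular, the order in which the nodes are smoothed is immaterial.

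\sssec{}
Fix a component $\Sigma$ of the space of non-constant free maps, of degree $d_0$. Fix $\tau\in\Sigma$ with $\tau(\infty)=y$.

For $t>0$ let $C_t$ be the projective line with coordinate $z$. As $t\to0$, let it degenerate to the chain $C_0$ of three lines with coordinates $z$, $tz$ and $z-1/t$. The point $\infty$ lies on the middle line. Given $f\in M_d(j)$, map the three lines by $f$, the constant $y$, and $\tau$. This map is unobstructed along $A+[\infty]$. Smoothing it defines the \emph{stabilization map}
$$\sigma:M_d(j)\to M_{d+d_0}(j),$$
which can be chosen continuously in $j$.

\sssec{}
Let $\CP_d(j)$ be the manifold of nodal maps $(g,a,\tau')$, unobstructed along $A+[\infty]$, where
$$g\in M_{d-d_0}(j),\qquad a\in\BA^1-A,\qquad \tau'\in\Sigma,\qquad \tau'(\infty)=g(a).$$
Smoothing the node defines $\gamma:\CP_d(j)\to M_d(j)$.

\ssec{Quasi-maps}

\sssec{}
Fix $\hat y\in\hat Y$ over $y$. Let $Q_d=Q_d(y)$ be the affine variety of polynomials
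$$F=\hat yz^d+c_1z^{d-1}+\dots+c_d,\qquad c_m\in V,$$
that take values in $\hat Y$. Each $F$ factors uniquely as $P\cdot G$, where $P$ is a monic scalar polynomial and $G$ has no zeros. We use the corresponding lower-case letter $g$ for the map $\BP^1\to Y$ defined by $G$. The locus $P=1$ is $M_d$.

The group $\BC^\times$ acts by $(s\cdot F)(z)=s^dF(z/s)$. The coordinate $c_m$ has weight $m$, so the action contracts $Q_d$ to a point.

\sssec{}
Call $F=P\cdot G$ \emph{admissible} if, for every root $a\neq0$ of $P$ of multiplicity $\mu$, some stable map of genus $0$ and degree $\mu$ passes through $g(a)$. By Gromov compactness, the admissible points form a closed cone $Q_d^{\ad}$. It contains every $F$ that is, near each non-zero root, a uniform limit of maps to $\hat Y-\{0\}$.

\begin{lem}\label{l:ad}
Let $N\subset M_{d-b}$ be a subvariety. The admissible points $P\cdot G\in Q_d$ with $g\in N$ form a set of dimension at most $\dim N+rb/2$.
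\end{lem}

\begin{proof}
At a non-zero root, $r\mu$ is a positive integer. Rational curves of anticanonical degree $1$ are not free, so they sweep out a closed set missing $y$. For fixed $g$, a root with $r\mu=1$ therefore has finitely many possible positions. There are at most $rb/2$ other non-zero roots.
\end{proof}

\ssec{Large families}\label{ss:large}

\emph{From here to the end of Sect.~\ref{s:shed} we assume that $Y$ has no $a$-covers.}

One consequence is that $\ev_\infty:\Sigma\to Y$ has irreducible general fiber \cite[Proposition 5.15]{LT}. Indeed, the curves of $\Sigma$ lift to a resolution of the Stein factorization, and a dimension count shows that they have degree $0$ on its ramification divisor. The other consequence we need is the following.

\begin{prop}\label{p:large}
There is $\eta>0$ with the following property. Let $N$ be an irreducible variety of maps $\BP^1\to Y$ of degree $d$, one of which passes through a generic point. Suppose $\dim N>(1-\eta)rd+n$. Then, for general $w\in\BP^1$, the map $\ev_w:N\to Y$ is dominant, has irreducible general fiber, and misses only a set of codimension at least $2$.
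\end{prop}

\begin{proof}
{\bf Step 1.} Let $Z\to Y$ be a morphism from a smooth projective variety of positive dimension. Suppose that it is generically finite onto its image, that the image contains a generic point, and that it is not birational onto $Y$. We claim that $K_Z+rL$ is big.

If $Z$ dominates $Y$, this is the hypothesis. Otherwise, spread $Z$ out over $\BC_0$ to a covering family. Cut the base down to a very general subvariety of dimension $n-\dim Z$, and then replace it by a non-trivial finite cover. A smooth projective model $Y'$ of the total space has degree at least $2$ over $Y$. So $K_{Y'}+rL$ is big, and so is its restriction to a very general fiber.

By \cite[Theorem 1.3]{HL}, the pseudo-effective thresholds of nef and big Cartier divisors on smooth projective varieties of bounded dimension satisfy the ascending chain condition. Hence there is a rational $\eta\in(0,1)$ such that $K_Z+(1-\eta)rL$ is pseudo-effective for all such $Z$. We also require $\eta r\leq1/(2L^n)$.

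\medskip\noindent{\bf Step 2.} Let $\CY\to\BP^1$ be a smooth projective model of the Stein factorization of $\ev:N\times\BP^1\to Y\times\BP^1$, with very general fiber $Z$. General members of $N$ lift to sections $C$, and these cover $\CY$. Therefore
$$\dim N\leq -K_{\CY/\BP^1}\cdot C+n.$$

We use weak positivity in the following form \cite[Theorem 3.4]{CP}. If $(\CY,\Delta)$ is a log smooth klt pair and $K_Z+\Delta|_Z$ is pseudo-effective, then so is $K_{\CY/\BP^1}+\Delta$.

If $Z\to Y$ is not birational, apply this to a general $\Delta\sim_{\mathbb Q}(1-\eta)rL$ and intersect with $C$. We get $\dim N\leq(1-\eta)rd+n$, a contradiction. This proves the first two assertions.

\medskip\noindent{\bf Step 3.} Suppose that the image of $\ev$ misses the general point of a prime divisor $D\subset Y\times\BP^1$ dominating $\BP^1$. After blowing up $\CY$ and shrinking $N$, we may assume that $N\times\BP^1\to\CY$ is flat and that the strict transform $\tilde D$ is smooth. Flat maps are open, so $\tilde D\cdot C=0$.

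Let $D_w\subset Y$ be the fiber of $D$ and put $\lambda=1/(D_w\cdot L^{n-1})$. The divisor $\lambda D_w$ has multiplicity at most $1$ everywhere, so $(Y,\lambda D_w)$ is log canonical. All discrepancies of $Y$ are at least $1$. Hence $K_{Z/Y}+\frac12\tilde D|_Z$ is at least the pullback of $\frac12\lambda D_w\equiv L/(2L^n)$.

It follows that $K_Z+\frac12\tilde D|_Z+(1-\eta)rL$ is pseudo-effective. Adding $\frac12\tilde D$ to $\Delta$ in Step 2 gives the same contradiction.
\end{proof}

\begin{cor}\label{c:free}
There is $\delta>0$ such that, for large $d$, the maps that are not $\lceil\delta d\rceil$-free have codimension at least $\delta d$ in $M_d$.
\end{cor}

\begin{proof}
Take $\delta$ with $(n+1)\delta<\eta r$, and put $k=\lceil\delta d\rceil$. If the locus had smaller codimension, fixing the values at $k$ points would give a subvariety $N$ of it to which Proposition \ref{p:large} applies. By generic smoothness of $\ev_w$, a general member of $N$ is $k$-free, which is absurd.
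\end{proof}

\ssec{Statement of the stability theorem}

\begin{thm}\label{t:stab}
Suppose that $Y$ has no $a$-covers. For all $i$ and $k$ there is $d(i,k)$ such that
$$\sigma_*:H_i(M_d(j),\BZ)\to H_i(M_{d+d_0}(j),\BZ)$$
is an isomorphism for all $d\geq d(i,k)$ and all $j\in J_k$.
\end{thm}

\section{Deforming a curve near a degeneration}

Limits of free curves can have obstructed components. In this section we show that these can be carried along while the other components move, provided that enough jets are kept fixed.

\ssec{Perturbations}\label{ss:pert}

\sssec{}
Take a general projection $Y\to\BP^n$ defined by sections of $L_0$. Let $\Theta=\{\theta=0\}\in|L|$ be the sum of its ramification divisor and the preimage of the hyperplane at infinity. We can arrange that $\Theta$ misses any given finite set. We get an \'etale map $x:Y-\Theta\to\BC^n$. The $\theta x_i$ are linear forms on $V$, and the $\theta\,\partial/\partial x_i$ are regular sections of $T_Y\otimes L$.

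The Fubini--Study norm $\|\theta\|$ is a Lipschitz function on $Y$. So there are constants $\epsilon_0$ and $C$ with the following property. If $v\in Y-\Theta$ and $u\in\BC^n$ satisfy $|u|\leq\epsilon_0\|\theta(v)\|^2$, then the flow of $\sum u_i\,\partial/\partial x_i$ from $v$ exists for unit time. Its endpoint $v\boxplus u$ satisfies
\begin{equation}\label{e:flow}
\operatorname{dist}(v,v\boxplus u)\leq C\,\frac{|u|}{\|\theta(v)\|},\qquad \frac12\leq\frac{\|\theta(v\boxplus u)\|}{\|\theta(v)\|}\leq2.
\end{equation}

\sssec{}\label{sss:max}
Let $\Omega$ be a closed disc or annulus, and let $f:\Omega\to Y$ be holomorphic with $\|\theta\circ f\|\geq\epsilon$ on $\partial\Omega$. Let $u:\Omega\to\BC^n$ be holomorphic and vanish on $2f^*\Theta+A$, where $A$ is an effective divisor.

In terms of a local lift $F$ of $f$ to $\hat Y-\{0\}$, we have $|u|/\|\theta\circ f\|^2=|u/\theta(F)^2|\cdot|F|^2$. This function is subharmonic. So $f\boxplus u$ is defined as soon as $|u|\leq\epsilon_0\epsilon^2$ on $\partial\Omega$, however wild $f$ is inside. By \eqref{e:flow}, the map $f\boxplus u$ extends holomorphically over $f^*\Theta$, meets $\Theta$ in the same divisor as $f$, and agrees with $f$ on $A$.

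\sssec{}\label{sss:ift}
We shall cut curves along circles, and use holomorphic maps on the pieces whose boundary values are of Sobolev class $W^{1,2}$. These form Hilbert manifolds. A node $\zeta\zeta'=t$ that maps into a chart is one more piece, on which maps have the form $a(\zeta)+b(\zeta')$; see \cite{RRS}. The linearization of the equations that match the pieces is a \v Cech differential.

We use the implicit function theorem in the following form. Let $\Phi_\nu$ and $\Phi$ be holomorphic maps of Hilbert manifolds, depending continuously on a point of a compact polyhedron. Suppose that $\Phi_\nu\to\Phi$ uniformly near a continuous family of zeros of $\Phi$ at which $d\Phi$ is onto. Then this family is the limit of continuous families of zeros of $\Phi_\nu$, for large $\nu$, at which $d\Phi_\nu$ is onto. They can be chosen to extend given such families over a subpolyhedron.

\ssec{Lifting a deformation of the limit}

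\sssec{}\label{sss:control}
Let $f_\nu:\BP^1\to Y$ be maps of a fixed degree that converge to $g:\BP^1\to Y$ away from a finite set $S$. Let $A_\nu$ be effective divisors that converge to a divisor supported on $S$. For $a\in S$, let $\mu_a$ be the degree lost at $a$ and $\kappa_a$ the multiplicity of $\lim A_\nu$. We call
$$B=\sum_{a\in S}(2\mu_a+\kappa_a+1)[a]$$
the \emph{control divisor}.

There is a variant with two scales. Suppose that we have such limits $g$ and $g'$ in the coordinates $z$ and $z'=\lambda_\nu/z$, where $\lambda_\nu\to0$. Then each limit has a control divisor. At the two points $z=0$ and $z'=0$, the numbers $\mu$ and $\kappa$ now count only the degree and the marked points that are lost in the annulus between the two scales.

\begin{lem}\label{l:lift}
Let $g_t$, $t\in[0,1]$, be a path of maps that starts at $g$, is unobstructed along $B$, and is constant on $B$. We allow $g_1$ to have a bubble from $\Sigma$ attached outside $S$.

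Then, for large $\nu$, there is a path $f_{\nu,t}$ that starts at $f_\nu$, is unobstructed along $A_\nu$, and is constant on $A_\nu$. It converges to $g_t$ with the same losses of degree. If $g_1$ has a bubble from $\Sigma$, so does $f_{\nu,1}$. Moreover:

\noindent{\rm(a)} The same holds with two scales and a path at each. It also holds in families over a compact polyhedron, if the set $S$ and the limit values on it are constant.

\noindent{\rm(b)} With one scale, it suffices that $g_t\circ\zeta_t$ be constant on $B$ and that $g_t$ be unobstructed along $\zeta_t(B)$. Here $\zeta_t$ is a path of holomorphic embeddings of a neighborhood of $S$, starting at the identity and equal to the identity on $\lim A_\nu$.
\end{lem}

\begin{proof}
Choose $\Theta$ missing the limit values at the points of $S$. Cut along small circles around these points. The \emph{thin} pieces are the resulting discs and, with two scales, the annulus between them. The remaining one or two pieces are \emph{thick}, and $f_\nu$ converges on them.

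Consider a boundary circle of a thin piece, with center $a$ and coordinate $\zeta$ vanishing at $a$. Put
$$b_{\nu,a}(\zeta)=\zeta\prod_p\bigl(\zeta-\zeta(p)\bigr),$$
where $p$ runs, with multiplicity, over the points of $2f_\nu^*\Theta+A_\nu$ in that piece. On its own circle, $b_{\nu,a}$ tends to $\zeta^{2\mu_a+\kappa_a+1}$. In the case of the annulus, it tends to $0$ on the other circle.

Take as unknowns the maps on the thick pieces and, for each circle, a $\BC^n$-valued holomorphic function $\xi_a$ on the $\zeta$-disc. On a thin piece use the map $f_\nu\boxplus\sum_ab_{\nu,a}\xi_a$. The matching equations $\Phi_\nu$ converge to the equations $\Phi$ that match the thick maps with $g\boxplus\zeta^{2\mu_a+\kappa_a+1}\xi_a$.

If the circles are small, the path $g_t$ is a path of zeros of $\Phi$ within the range allowed by Sect.~\ref{sss:max}. The cokernel of $d\Phi$ is $H^1(g_t^*T_Y(-B))=0$, or the sum of two such groups. So Sect.~\ref{sss:ift} gives $f_{\nu,t}$. Variations of the unknowns are sections of $f_{\nu,t}^*T_Y(-A_\nu)$ on the pieces. Hence the surjectivity of $d\Phi_\nu$ shows that $f_{\nu,t}$ is unobstructed. This proves the main statement and (a).

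For (b), choose $\zeta_{t,\nu}\to\zeta_t$ equal to the identity on $A_\nu$, and use $f_\nu\circ\zeta_{t,\nu}^{-1}$ in place of $f_\nu$ on the thin pieces. Divide $[0,1]$ into finitely many intervals on each of which the circles can be kept fixed, and treat these in turn.
\end{proof}

\ssec{Shedding a bubble}

We say that $f$ \emph{sheds a bubble relative to $A$} if there is a path of maps starting at $f$, unobstructed along $A$ and constant on $A$, that ends at a map with one bubble from $\Sigma$ attached outside $A$. The following will be proved in Sect.~\ref{s:shed}.

\begin{prop}\label{p:shed}
Fix $k$. If $e$ is large, then for every $j:A\to Y$ in $J_k$, every $f\in M_e(j)$ sheds a bubble relative to $A$.
\end{prop}

This is a statement about connected components of algebraic moduli spaces, so it is invariant under $\operatorname{Aut}(\BC/\BC_0)$. The bound on $e$ is therefore the same for all generic base points.

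\section{Proof of the stability theorem}

\ssec{The inductive step}

\sssec{}
Assume Theorem \ref{t:stab} in homological degrees less than $i$, for all $k$. Throughout this section, $d$ is large in terms of $i$ and $k$ alone. By Corollary \ref{c:free}, imposing a bounded amount of extra freeness does not change the cohomology of our spaces in degrees at most $i$. We use this without comment.

For a stabilization map $\sigma:X'\to X$, write
$$\sK(X)=\ker\bigl(\sigma^*:H^i(X)\to H^i(X')\bigr).$$

\begin{prop}\label{p:inj}
For large $d$, we have $\sK(M_d(j))=0$ for every $j\in J_k$ and every coefficient field.
\end{prop}

\sssec{}
Let us first see that this completes the induction. The homology groups involved are finitely generated. So the proposition and the inductive hypothesis imply that $\sigma_*$ is onto on $H_i(-,\BZ)$ for large $d$.

By Poincar\'e duality, the groups $H_i(M_d(j),\BZ)$ are the stalks of a constructible sheaf on $J_k$, namely a higher direct image with compact supports. Since $\sigma$ is continuous in $j$, it gives surjections between these sheaves. An algebraically constructible sheaf of finitely generated abelian groups is Noetherian. So, in each residue class of $d$ modulo $d_0$, the surjections are eventually isomorphisms.

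The rest of this section proves Proposition \ref{p:inj}.

\ssec{The lowest unstable degree}

\begin{lem}\label{l:lowest}
Let $\pi:X\to S$ and $\pi':X'\to S$ be smooth morphisms to a smooth irreducible variety. Let $\sigma:X'\to X$ be a continuous map over $S$ that induces isomorphisms on $H^{<i}$ of all fibers. Let $\CF$ be the fiber of $R\pi_*\Bbbk\to R\pi'_*\Bbbk$.

Then $\CF$ lives in degrees $\geq i$, and $H^i(\CF)$ has no sections supported on a proper subvariety. For general $s$, restriction identifies $\sK(X)$ with the monodromy invariants in $\sK(X_s)$.
\end{lem}

\begin{proof}
By smoothness, the $!$-stalk of $\CF$ at any $s$ is the fiber of $R\Gamma(X_s)\to R\Gamma(X'_s)$, shifted up by $2\dim S$. Hence the $!$-restriction of $\CF$ to a subvariety of codimension $c$ lives in degrees $\geq i+2c$. This gives the first two assertions.

It also shows that $H^i(S,\CF)$ is unchanged when $S$ is replaced by a dense Zariski open subset. So this group maps isomorphically to the invariants in $\sK(X_s)$. The isomorphism factors through the surjection $H^i(S,\CF)\to\sK(X)$.
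\end{proof}

\begin{lem}\label{l:vanish}
If $\alpha\in\sK(M_d(j))$, then $\gamma^*\alpha=0$ in $H^i(\CP_d(j))$.
\end{lem}

\begin{proof}
Let $M'$ be the $(k+1)$-free part of $M_{d-d_0}(j)$, and put $U=\BA^1-A$. Up to a subset of large codimension, $\CP_d(j)$ is $\CP=(M'\times U)\times_Y\Sigma$. Since $\gamma$ commutes with stabilization, $\gamma^*\alpha\in\sK(\CP)$.

Apply Lemma \ref{l:lowest} over $U\times Y$ and over $U\times\Sigma$. The fibers are the same. So are the monodromy groups, because $\Sigma\to Y$ has irreducible general fiber. Hence $\sK(\CP)=\sK(M'\times U)$. The lemma over $U$ identifies the latter with $\sK(M')$. Thus $\gamma^*\alpha$ is pulled back from a class $\alpha'$ on $M'$.

A compact cycle in $M'$ lifts to $\CP$: take $a$ large and positive, so that $g(a)$ is close to $y$, and take $\tau'$ close to $\tau$. The map $\gamma$ on this lift is homotopic to $\sigma$, since both smooth the same maps from $C_0$. Therefore $\alpha'=\sigma^*\alpha=0$.
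\end{proof}

\ssec{The degeneration}

\sssec{}
Suppose that $0\neq\alpha\in\sK(M_d(j))$. After a translation, $0\notin A$. Apply Lemma \ref{l:lowest} to evaluation at $0$. It shows that, for a suitable generic $y'$, the class $\alpha$ remains non-zero on
$$X=M_d\bigl(j\sqcup(0\mapsto y')\bigr).$$
This variety has dimension $D=rd-c_1$, where $c_1=n(k+1)$.

\sssec{}\label{sss:const}
We fix some constants, all independent of $d$. Put $k_2=\lceil6c_1/r\rceil+2k+1$. Choose an integer $c$ so large that, for all $m\geq(c-2c_1)/r$:
\begin{itemize}
\item Proposition \ref{p:shed} holds in degree $m$ for divisors of degree at most $k_2$;
\item the maps that are not $k_2$-free have codimension greater than $c_1$ in $M_m$.
\end{itemize}
Then choose integers $p$ and $b$ with
$$p\geq k+c+i,\qquad rp\geq c+c_1,\qquad rb/2>c+c_1+i,$$
and put $k_1=k+p+1$.

\sssec{}
For $F\in X$, write $F$ as a scalar multiple of $\hat y'+v_1z+v_2z^2+\cdots$. Set
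$$\rho(F)=[1:v_1:\dots:v_p]\in\BW.$$
Here $\BW$ is the weighted projective space of $\BC\oplus V^p$ in which $\BC$ has weight $1$ and $v_m$ has weight $m$. Let $T\subset\BW$ be the intersection of $c$ general very ample hypersurfaces.

The point $\rho(F)$ determines the restriction of $f$ to $(p+1)[0]$. So the fibers of $\rho$ have dimension at most $rd-n(p+1)$, and $R\rho_*\Bbbk\in{}^pD^{\geq n(p-k)}$. The complement of $T$ is a union of $c$ affine open sets, and $n(p-k)\geq c+i$. By Artin vanishing, the restriction map
\begin{equation}\label{e:lef}
H^i(X)\to H^i(T,R\rho_*\Bbbk)
\end{equation}
is injective.

\sssec{}\label{sss:nearby}
Embed $X\times(0,\infty)$ in $Q_d\times\BW\times[0,\infty)$ by $(F,s)\mapsto(s\cdot F,\rho(F),s)$. Take the derived direct image of the constant sheaf and restrict it to $s=0$. This is a complex of nearby cycles on $Q_d\times\BW$. Restrict it to $Q_d\times T$, and let $\CN$ be its direct image on $Q_d$.

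The construction is equivariant for the contracting action of $\mathbb R_{>0}$ on $Q_d\times[0,\infty)$. Hence $H^*(Q_d,\CN)=H^*(T,R\rho_*\Bbbk)$. By \eqref{e:lef}, the class $\alpha$ gives a non-zero class $\alpha_T\in H^i(Q_d,\CN)$.

Nearby cycles commute with restriction to the general $T$ and with proper direct image. So $\CN$ is also the complex of nearby cycles of the family $s\cdot\rho^{-1}(T)\subset Q_d$, whose members are smooth of dimension $D-c$. Therefore
\begin{equation}\label{e:depth}
\CN\in{}^pD^{\geq D-c}.
\end{equation}
Moreover, $\CN$ lives in degrees $\geq0$ and is supported on $Q_d^{\ad}$.

\sssec{}
Set
$$Q_d^\circ=\{P\cdot G:\ \deg P\leq b\text{ and $g$ is $(k_1+3\deg P)$-free}\}.$$
This set is open, by Lemma \ref{l:lift} applied to a constant path. By Lemma \ref{l:ad} and Corollary \ref{c:free}, its complement in $Q_d^{\ad}$ has dimension less than $D-c-i$. So \eqref{e:depth} shows that $\alpha_T$ remains non-zero on $Q_d^\circ$.

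\ssec{The local structure of $\CN$}\label{ss:local}

\sssec{}
Fix $F^0=P\cdot G\in Q_d^\circ$. Let $a$ be $0$ or a root of $P$, and let $\mu$ be its multiplicity in $P$. Choose $\Theta$ missing all the points $g(a)$.

For $F$ near $F^0$, let $q$ be the monic polynomial whose roots are the $\mu$ zeros of $\theta(F)$ near $a$. Put $\bar F=qF/\theta(F)$. For $a=0$, let $A_s(z)$ be the monic polynomial with divisor $sA+(p+1)[0]$. For $a\neq0$, let $A_s(z)=z-a$.

The function $q\cdot(x\circ f)$ is holomorphic near $a$. By Weierstrass division, it is uniquely of the form
$$R+q^3A_s\,\xi,$$
where $R$ is a polynomial of degree less than $\deg(q^3A_s)$. We have $\|\theta\circ f\|=|q|/|\bar F|$, and $A_s$ is small near $(z,s)=(a,0)$. So $f\boxplus(-q^2A_s\xi)$ is defined on a small disc. Let $F^{\red}$ be its lift to $\hat Y$ with $\theta(F^{\red})=q$. By \eqref{e:flow}, $F^{\red}$ has the same zeros as $\bar F$ and is congruent to it modulo $A_s$.

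The map $F^{\red}$ is determined by $q$ and $R$. So the maps of this form near $(F^0)^{\red}$ make up a finite-dimensional analytic germ $\Loc_a$; for $a=0$ we include $s$ as a coordinate. This germ depends only on $\mu$ and on the jet of $g$ at $a$ of length $2\mu+\deg A_s$.

\sssec{}\label{sss:product}
Near $(F^0,0)$, the map
$$Q_d\times[0,\infty)\to\prod_a\Loc_a$$
is a projection whose fiber is a ball. Indeed, use $F^{\red}\boxplus q^2A_s\xi$ on the discs and solve the matching equations as in Lemma \ref{l:lift}, with the points of the $\Loc_a$ as parameters. The linearization is onto because the jet lengths add up to at most $k_1+3\deg P$.

The conditions that define $\CN$ can be read off from the $\Loc_a$. This is clear for the absence of zeros and for the jets along $sA+[0]$. The point $\rho(s^{-1}\cdot F)$ changes when $F$ is multiplied by the unit $q/\theta(F)$. But it changes by an automorphism of $\BW$ that tends to the identity as $s\to0$, and this does not affect nearby cycles.

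Thus $\CN$ is locally the pullback of an external product. One factor is a complex $\CN_0$ on the locus $s=0$ of $\Loc_0$. For $a\neq0$, the factor is the direct image of the constant sheaf from the maps without zeros in $\Loc_a$.

\sssec{}\label{sss:strata}
Let $Z_e\subset Q_d^\circ$ be the locus where $P$ vanishes to order exactly $e$ at $0$, and let $Z_e^\circ$ be its open part $P=z^e$. Let $\pi_e$ send a point of $Z_e$ to the jet of $g$ at $0$ of length $2e+k_1$. It is smooth on $Z_e^\circ$. We obtain two facts.

\smallskip\noindent(a) The $!$-restriction of $\CN$ to $Z_e$ is the derived direct image of its restriction to $Z_e^\circ$.

\smallskip\noindent(b) Let $O$ be a small open set of jets. The same $\Theta$ and the same $\Loc_0$ serve at all points of $Z_e^\circ$ over $O$. So the $*$- and $!$-restrictions of $\CN$ to this set are pulled back from complexes on $O$ that do not depend on $d$.

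\sssec{}\label{sss:family}
We next define stabilization on $H^*(Q_d^\circ,\CN)$. In degree $d-d_0$, define $\CN$ using the same $T$.

Let $\CQ$ be the space of quasi-maps from the curves $C_t$ of Sect.~\ref{ss:gluing} with the following fibers. Over $t>0$ the fiber is $Q_d^\circ$. Over $t=0$ it consists of a point of $Q^\circ_{d-d_0}$, the constant $y$, and a map in a small ball around $\tau$ in $M_{d_0}$. The definition of $\CN$ makes sense on $\CQ$, and Sect.~\ref{sss:product} applies with $t$ as one more parameter. So $\CN$ is locally constant in $t$, and we get
$$\sigma^*:R\Gamma(Q_d^\circ,\CN)=R\Gamma(\CQ_{t>0},\CN)=R\Gamma(\CQ,\CN)\to R\Gamma(Q^\circ_{d-d_0},\CN).$$

By construction this is compatible with $\sigma^*$ on $X$, so $\sigma^*\alpha_T=0$. Statements (a) and (b) also hold on $\CQ$. Hence $\sigma^*$ respects the filtration by $e$ and by strata of jets. Over a given jet, it is the usual stabilization tensored with the identity of the coefficient complex.

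\ssec{Detecting the class on a constant bubble}

\sssec{}
For each $e\leq b$, stratify the space of jets by smooth irreducible varieties $S$. We arrange that the $!$-restriction of $\CN$ to $W=\pi_e^{-1}(S)\cap Z_e^\circ$ is, locally on $S$, the pullback of a constant complex $\CM$. This is possible because $\CN$ is constructible and $\pi_e$ is smooth. By \eqref{e:depth}, the complex $\CM$ lives in degrees $\geq\max(0,D-c-\dim W)$.

The fiber of the map $\sigma^*$ of Sect.~\ref{sss:family} now has a finite filtration indexed by the strata. The term attached to $S$ is the cohomology of $S$ with coefficients in a complex that is locally $\CF\otimes\CM$. Here $\CF$ is the complex of Lemma \ref{l:lowest} for $W\to S$. That lemma applies by the inductive hypothesis, since the jets have bounded length. Thus all terms live in degrees $\geq i$, and in degree $i$ they are
$$H^0\bigl(S,H^i(\CF)\otimes H^0(\CM)\bigr).$$

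\sssec{}
Lift $\alpha_T$ to the fiber of $\sigma^*$. Build up $Q_d^\circ$ by open subsets, one stratum at a time, and stop at the first on which the lift is non-zero. There it comes from a non-zero section of $H^i(\CF)\otimes H^0(\CM)$ on the last stratum $S$.

In particular $H^0(\CM)\neq0$, so $\dim W\geq D-c$. Since $\dim W\leq r(d-e)$, we obtain
\begin{equation}\label{e:e}
re\leq c+c_1.
\end{equation}

By Lemma \ref{l:lowest}, the section is non-zero at a general $o\in S$. Since $\CN_0$ lives in degrees $\geq0$, the space $H^0(\CM)$ injects into $H^0(\CN_0)_o$. So the restriction of $\alpha_T$ to the fiber $W_o$ has a non-zero component in $H^i(W_o)\otimes H^0(\CN_0)_o$.

\sssec{}\label{sss:detect}
Choose a compact $i$-cycle $Z$ in $W_o$ that pairs non-trivially with this component. By Sect.~\ref{sss:product}, $Z$ can be moved to the fiber over any nearby point of $\Loc_0$. The resulting element of $H^0(\CN_0)_o$ is the germ of the locally constant function that evaluates $\alpha$ on the moved cycle.

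This germ is non-zero. So there is a sequence $(F_\nu,s_\nu)\to o$ in $\Loc_0$, with $s_\nu>0$, such that:
\begin{itemize}
\item $F_\nu$ has no zeros, and has the required jets along $s_\nu A+[0]$;
\item $\rho(s_\nu^{-1}\cdot F_\nu)$ tends to a point $\rho_\infty\in T$;
\item the moved cycles $Z_\nu$ satisfy $\langle\alpha,s_\nu^{-1}\cdot Z_\nu\rangle\neq0$.
\end{itemize}

\ssec{Conclusion of the proof}

\sssec{Step 1}
We extract the bubble through $y'$. Write $F_\nu=\sum_ma_{\nu,m}z^m$. The limit of $F_\nu$ vanishes to order exactly $e$ at $0$. Put
$$\lambda_\nu=\min\Bigl(s_\nu,\ \min_{1\leq m\leq e}\bigl(|a_{\nu,0}|/|a_{\nu,m}|\bigr)^{1/m}\Bigr).$$
Scale $F_\nu(\lambda_\nu u)$ so that its constant term is $\hat y'$. Its coefficients of index at most $e$ are bounded, and the sum of the remaining terms tends to zero on compact sets. So, along a subsequence, it converges to a polynomial $\hat y'+v_1u+\dots+v_eu^e$, and $\lambda_\nu/s_\nu$ converges to some $v_0$. By the choice of $\lambda_\nu$, not all of $v_0,\dots,v_e$ vanish.

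By \eqref{e:e} we have $e\leq p$, and therefore
$$\rho_\infty=[v_0:v_1:\dots:v_e:0:\dots:0].$$
In the coordinate $z'=\lambda_\nu/z=1/u$, the limit polynomial is an admissible point $P\cdot H\in Q_e(y')$ with coefficients $v_1,\dots,v_e$.

\sssec{Step 2}
We show that this bubble is large and general. The variety $T$ is general of codimension $c$. So we may assume that it misses the projectivization of $\BC\times E$, for any finite list of cones $E\subset V^p$ of dimension less than $c$ given in advance.

For each $e$ satisfying \eqref{e:e}, the following subsets of $Q_e^{\ad}(y')$ have dimension less than $c$, by Lemma \ref{l:ad} and Sect.~\ref{sss:const}:
\begin{itemize}
\item all of $Q_e^{\ad}(y')$, if $re<c$;
\item the locus $\deg P>2c_1/r$;
\item the part of the remaining locus where $h$ is not $k_2$-free.
\end{itemize}
Since $\rho_\infty\in T$, it follows that $\deg P\leq2c_1/r$, that $\deg h\geq(c-2c_1)/r$, and that $h$ is $k_2$-free.

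\sssec{Step 3}
Mark the curves of $Z_\nu$ by $s_\nu A+[\infty]$. In the coordinate $z$ they converge to the curves of $Z$. In the coordinate $z'$ they all converge to $h$, by \eqref{e:flow}.

The control divisor $B'$ of $h$ has degree at most $3\deg P+2k+1\leq k_2$. It avoids $z'=\infty$, because $\lambda_\nu\leq s_\nu$ and $0\notin A$. By Proposition \ref{p:shed}, the curve $h$ sheds a bubble relative to $B'$. The curves of $Z$ are $(k_1+3e)$-free, so they are unobstructed along their own control divisor.

Apply Lemma \ref{l:lift}(a) with this path for $h$ and the constant path for $Z$. For large $\nu$, we find that $s_\nu^{-1}\cdot Z_\nu$ is homologous in $M_d(j)$ to the image under $\gamma$ of a cycle in $\CP_d(j)$. By Lemma \ref{l:vanish}, the class $\alpha$ vanishes on it. This contradicts Sect.~\ref{sss:detect}, and proves Proposition \ref{p:inj}. \qed

\section{Proof of Proposition \ref{p:shed}}\label{s:shed}

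\ssec{Two lemmas}

The first lemma finds cyclic covers in the closure of every component.

\begin{lem}\label{l:sym}
Given $k$, $\epsilon>0$ and $m_0$, there is $m_1$ with the following property. Let $e$ be large, $j\in J_k$, and $N$ a component of $M_e(j)$. Then there are an integer $\ell$ with $m=\lfloor e/\ell\rfloor\in[m_0,m_1]$ and a closed cone $W\subset Q_m^{\ad}$ with
$$\dim W\geq(1-\epsilon)rm,$$
such that, for every $G\in W$, the polynomial $z^{e-\ell m}G(z^\ell)$ is a limit of points $s\cdot F$ with $F\in N$ and $s\to0$.
\end{lem}

\sssec{}\label{sss:H}
The second lemma shows that cyclic covers of high degree shed bubbles. Let $(h_\nu,A_\nu)$ converge to $h$ as in Sect.~\ref{sss:control}, with a control divisor $B$ that contains $0$ and not $\infty$. Suppose that $h$ is $(\deg B+1)$-free. Let $\CH$ be the component containing $h$ of the variety of $(\deg B+1)$-free maps that agree with $h$ on $B+[0]$.

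\begin{lem}\label{l:wall}
Suppose that $\ev_\infty:\CH\to Y$ has irreducible general fiber and misses only a set of codimension at least $2$. Let $\ell_\nu\to\infty$. Then, for large $\nu$, the map $h_\nu(z^{\ell_\nu})$ sheds a bubble relative to the pullback of $A_\nu$.
\end{lem}

\ssec{Deduction of the proposition}

\sssec{Step 1}
Choose $\epsilon<\min(1/8,\delta/2r)$ small and then $m_0$ large. We require that Corollary \ref{c:free} hold in degrees at least $m_0/2$, and that for all $m\geq m_0$
\begin{equation}\label{e:small}
24\epsilon m+5\leq\delta m/2,\qquad n(24\epsilon m+5)<\eta rm/2.
\end{equation}

If one member of a component of $M_e(j)$ sheds a bubble, then all do. Suppose that the proposition fails for a sequence of components $N_\nu$ of degrees tending to infinity. Lemma \ref{l:sym} gives $\ell_\nu\to\infty$ and cones $W_\nu\subset Q_m^{\ad}$. Passing to a subsequence, we may assume that $m$ is constant.

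\sssec{Step 2}
Call $P\cdot H\in Q_m^{\ad}$ \emph{bad} if $\deg P>4\epsilon m$ or if $h$ is not $\lceil\delta m/2\rceil$-free. By Lemma \ref{l:ad} and Corollary \ref{c:free}, the closure of the bad set is a cone of some dimension $q<(1-\epsilon)rm$.

In the weighted projective space, the intersection of $q$ general very ample hypersurfaces misses the projectivization of this cone. It meets the projectivization of every $W_\nu$, and it is compact. So, along a subsequence, there are points $P_\nu\cdot H_\nu\in W_\nu$ that converge to a point $P\cdot H$ which is not bad. We may assume that the $P_\nu$ converge as well.

Put $A_\nu=3\operatorname{div}P_\nu+3[0]$. The control divisor $B$ of $(h_\nu,A_\nu)$ has degree at most $6\deg P+4$. By \eqref{e:small}, we are in the setting of Sect.~\ref{sss:H}, and Proposition \ref{p:large} applies to $\CH$. Also, $h_\nu^*T_Y(-A_\nu)$ is nef for large $\nu$, by Lemma \ref{l:lift} for the constant path and the divisors $A_\nu+[0]$.

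Let $\phi_\lambda(w)=w/(1+\lambda w)$. For a small general $\lambda$, the pullbacks of $h_\nu$, $A_\nu$ and $h$ under $\phi_\lambda$ satisfy the hypotheses of Lemma \ref{l:wall}. Fix $\nu$ large and write $\ell=\ell_\nu>k$. Then $h_\nu(\phi_\lambda(z^\ell))$ sheds a bubble relative to the pullback of $A_\nu$.

\sssec{Step 3}
By Lemma \ref{l:sym}, there is a sequence of rescaled members of $N_\nu$ that converges to $h_\nu(z^\ell)$ and whose marked divisors converge to $k[0]$. Its control divisor is at most the pullback of $A_\nu$ under $z^\ell$.

Apply Lemma \ref{l:lift}(b) to the path $h_\nu(\phi_{t\lambda}(z^\ell))$. The coordinate change is $\zeta_t(z)=z(1-t\lambda z^\ell)^{-1/\ell}$, which is the identity on $k[0]$. The path is unobstructed because $h_\nu^*T_Y(-A_\nu)$ is nef.

Then apply Lemma \ref{l:lift} to the path found in Step 2. After undoing the rescaling, we see that a member of $N_\nu$ sheds a bubble. This is a contradiction. \qed

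\ssec{Proof of Lemma \ref{l:sym}}

Filter the coordinate ring of the closure $\bar N\subset Q_e$ by weight, and let $R$ be the associated graded ring. Its spectrum $N_0$ is the set of limits of $s\cdot F$ with $F\in N$ and $s\to0$. It has dimension $D=re-nk$. Let $\chi(t)$ be the Hilbert series of $R$, and put
$$v=\lim_{t\to1}(1-t)^D\chi(t)>0.$$

\sssec{Step 1}
We bound $v$ from above. The variety $\bar N$ is a component of the zero set of equations of bounded degree in $V^e$. By B\'ezout's theorem, $\log\deg\bar N=O(e)$.

Take the basis of standard monomials for a term order refining the weights. It gives
$$v=\sum_Im_I\Big/\prod_{i\in I}w_i.$$
Here $I$ runs over the sets of $D$ coordinates, and the $w_i$ are their weights. The number $m_I$ counts the monomials in the other coordinates whose products with all monomials in $I$ are standard. Such monomials are linearly independent on $\bar N$ over the polynomials in $I$. Hence $m_I\leq\deg\bar N$.

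There are at most $2^{e\dim V}$ sets $I$. Each weight occurs $\dim V$ times, so a product of $D$ weights is at least $(\lfloor D/\dim V\rfloor!)^{\dim V}$. Therefore
\begin{equation}\label{e:upper}
-\log v\geq re\log e-O(e).
\end{equation}

\sssec{Step 2}
We bound $v$ from below. Let $D_\ell$ be the dimension of the locus in $N_0$ fixed by the $\ell$-th roots of unity. Then $\chi$ has a pole of order at most $D_\ell$ at a primitive $\ell$-th root of unity. Indeed, $\chi(t)\prod_{\ell\nmid w_i}(1-t^{w_i})$ is the alternating sum of the Hilbert series of Koszul homology modules, and these are supported on the fixed locus.

Let $\Psi_\ell$ be the cyclotomic polynomials. It follows that $\chi\cdot\prod_\ell\Psi_\ell^{D_\ell}$ is a polynomial with integer coefficients. Its value at $1$ is $\pm v\prod_{\ell\geq2}\Psi_\ell(1)^{D_\ell}$, which is therefore a non-zero integer. For $\ell\geq2$, the number $\log\Psi_\ell(1)$ is the von Mangoldt function $\Lambda(\ell)$. So
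\begin{equation}\label{e:lower}
\sum_{\ell\leq e}\Lambda(\ell)D_\ell\geq-\log v.
\end{equation}

\sssec{Step 3}
A fixed point has the form $z^{e-\ell m}G(z^\ell)$, with $m=\lfloor e/\ell\rfloor$ and $G\in Q_m$. It is a limit of points of $M_e$, so $G$ is admissible. By Lemma \ref{l:ad}, $D_\ell\leq re/\ell$.

Mertens' theorem says that $\sum_{\ell\leq x}\Lambda(\ell)/\ell=\log x+O(1)$. Together with \eqref{e:upper} and \eqref{e:lower}, it gives
$$\sum_{\ell\leq e}\Lambda(\ell)\Bigl(\frac{re}{\ell}-D_\ell\Bigr)\leq Ce,$$
where all terms are non-negative and $C$ is independent of $e$ and $N$.

Suppose that $D_\ell<(1-\epsilon)re/\ell$ for all $\ell$ between $e/m_1$ and $e/m_0$. Then the sum is at least $\epsilon re\,(\log(m_1/m_0)-O(1))$, which is impossible for large $m_1$. So the fixed locus for some $\ell$ in this range gives the required cone. \qed

\ssec{Proof of Lemma \ref{l:wall}}

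The map $h(z^\ell)$ is nearly constant on each side of the unit circle. We let $h$ vary along the circle, so as to drag the outside through a copy of a curve from $\Sigma$.

\sssec{Step 1}
The map $\ev_\infty:\CH\to Y$ is smooth. Over some dense Zariski open set $U$, it is a locally trivial fibration with connected fibers. A general $\tau_0\in\Sigma$ lies in its image and has $\tau_0(0),\tau_0(\infty)\in U$.

Consider the real analytic map $v\mapsto\tau_0\bigl(v/(1-|v|^2)\bigr)$ from the closed unit disc to $Y$. We claim that it lifts to $\CH$. Only finitely many points, all interior, map outside $U$. Lift small discs around them by smoothness. Join these discs by arcs to form a tree, and extend the lift along the arcs using connectedness of the fibers. The homotopy lifting property then extends it to the whole disc. Approximating and projecting back to the fibers, we may take the lift to be real analytic.

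Restrict the lift to $v=t/z$, with $t\in[0,1]$ and $|z|=1$, and continue it analytically in $z$. We get a path of holomorphic maps $z\mapsto H^t_z\in\CH$, defined near an annulus $\Omega=\{1/R\leq|z|\leq R\}$. They satisfy
$$H^t_z(\infty)=\tau_0(\psi_t(z)),\qquad\text{where }\psi_t(z)=\frac{t}{(1-t^2)z}.$$

The map $H^0$ is constant. Join $h$ to its value by a path in $\CH$, and apply Lemma \ref{l:lift} with the divisors $A_\nu+[0]$. Along the lifted path, the pullback of $T_Y$ twisted by $-A_\nu$ is nef. So the path stays unobstructed after composition with $z^{\ell_\nu}$. We may therefore assume that $H^0=h$.

\sssec{Step 2}
Let $\CE$ be the Hilbert manifold of unknowns, and $\Phi_\nu\to\Phi$ the equations, from the proof of Lemma \ref{l:lift} for $(h_\nu,A_\nu)$. Take the circles so small that every $H^t_z$ is a zero of $\Phi$. A zero $H$ of $\Phi_\nu$ defines a map $h_{\nu,H}$ that agrees with $h_\nu$ on $A_\nu$. Near $0$ it has the form $h_\nu\boxplus b_{\nu,0}\,\xi_0^H$. On $\CH$ we have $\xi_0^H(0)=0$.

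Write $\ell=\ell_\nu$. Take as new unknowns three holomorphic maps:
$$H:\Omega\to\CE,\qquad \xi:\{|z|\leq1/R\}\to\BC^n,\qquad \tau':\{|z|\geq R\}\cup\{\infty\}\to\Sigma.$$
Impose the equations
\begin{align*}
\Phi_\nu(H_z)&=0&&\text{on }\Omega,\\
\xi_0^{H_z}(z^\ell)&=\xi(z)&&\text{on }|z|=1/R,\\
H_z(z^\ell)&=\tau'_z(\psi_t(z))&&\text{on }|z|=R.
\end{align*}
In the last line, $H_z$ stands for its component on the thick piece.

A solution with $\xi$ small defines a curve $f_t$. On the inner disc, the annulus and the outer disc, it is given respectively by
$$h_\nu(z^\ell)\boxplus b_{\nu,0}(z^\ell)\xi(z),\qquad h_{\nu,H_z}(z^\ell),\qquad \tau'_z(\psi_t(z)).$$
It agrees with $h_\nu(z^\ell)$ on the pullback of $A_\nu$. At $t=1$ it acquires the bubble $\tau'_\infty\in\Sigma$ at $z=\infty$.

\sssec{Step 3}
As $\nu\to\infty$, these equations converge, uniformly in $t$. The limit is obtained by replacing $\Phi_\nu$ by $\Phi$, and $z^\ell$ by $0$ on the inner circle and by $\infty$ on the outer one. The error in the last two replacements is $O(\ell R^{-\ell})$. The limit system has the path of solutions $(H^t,0,\tau_0)$. We check that its linearization is onto.

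The members of $\CH$ are unobstructed along $B+[0]+[\infty]$. So the map
$$H\mapsto\bigl(\Phi(H),\xi_0^H(0),H(\infty)\bigr)$$
on $\CE$ is a submersion along $\CH$. Its differential along $H^t$ has a right inverse that is holomorphic in $z$, since an annulus is Stein. Hence, by varying $H$, we can realize any triple of data that is holomorphic on $\Omega$.

By Laurent decomposition, a section on either boundary circle is the sum of one holomorphic on $\Omega$ and one holomorphic on the adjacent disc. On the inner disc, the latter is realized by varying $\xi$. On the outer disc it is realized by varying $\tau'$, because $\tau_0$ is free. This proves surjectivity.

\sssec{Step 4}
At $t=0$, the curve $h_\nu(z^\ell)$ itself comes from a solution that tends to $(H^0,0,\tau_0)$. Namely, take $H$ constant and $\xi=0$, and obtain $\tau'$ from a local section of $\ev_0:\Sigma\to Y$. By Sect.~\ref{sss:ift}, for large $\nu$ this extends to a path of solutions at which the linearization is onto.

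Surjectivity shows that every section of $f_t^*T_Y$ on the circle $|z|=R$ is a difference of sections on its two sides that vanish on the pullback of $A_\nu$. So each $f_t$ is unobstructed along that divisor, and $f_t$ is the required path. \qed

\section{Applications}

\ssec{Proof of Theorem \ref{t:main}}

\sssec{{\rm(i)} implies {\rm(iii)}}
We use the following theorem of Beraldo \cite[Theorem 1.3.1 and Lemma 3.4.2]{Be}. There is a very free $h$ with $h(\infty)=y$ such that, if one stabilizes by attaching $\tau(z)=h(z^2)$ near the base point, the inclusions \eqref{e:incl} induce weak equivalences
$$\operatorname*{hocolim}_mM_{\beta+m[\tau]}\to\operatorname*{hocolim}_m\Omega^2_{\beta+m[\tau]}Y\simeq\Omega^2_\beta Y.$$
Take $\Sigma$ to be the component of this $\tau$. By Theorem \ref{t:stab} with $k=0$, all transition maps on the left are isomorphisms on $H_i$ once $\beta$ has large degree. This gives (iii).

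\sssec{{\rm(iii)} implies {\rm(ii)}}
The manifold $Y$ is simply connected, so $\Omega^2_\beta Y$ is connected. Hence so is $M_\beta$, in large degree. The space of free maps of class $\beta$ is smooth, and each of its components meets $M_\beta$. So it is irreducible.

\sssec{{\rm(ii)} implies {\rm(i)}}
Suppose that $\pi:Y'\to Y$ is an $a$-cover, with ramification divisor $R$.

We first find a free curve disjoint from $R$. Choose $\Delta\sim_{\mathbb Q}-\pi^*K_Y$ with $(Y',\Delta)$ klt. The divisor $K_{Y'}+\Delta\sim_{\mathbb Q}R$ is effective but not big, while $\Delta$ is big. By \cite{BCHM}, we can pass to a good minimal model of $(Y',\Delta)$, and then run the minimal model program for the canonical divisor over its Iitaka base. This gives a birational contraction from $Y'$ to a Mori fiber space on whose fibers $K+\Delta$ is trivial.

The general fiber is a klt Fano variety. By \cite[Theorem 1.1]{Xu}, every klt Fano variety has a non-constant free rational curve in its smooth locus. A general deformation of this curve avoids any given set of codimension $2$. So it lifts to a free curve $C$ on $Y'$ with $R\cdot C=0$, which we may take disjoint from $R$. Thus $\pi$ is \'etale near $C$, and every map close to a multiple cover of $\pi(C)$ lifts to $Y'$.

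Let $U\subset Y$ be a dense open set over which $\pi$ is finite \'etale. By \cite[Theorem 1.1]{Ko2}, through any point of $U$ there is a rational curve $f$ such that $\pi_1(f^{-1}U)\to\pi_1(U)$ is onto. Take the point to be generic, so that $f$ is free. The surjectivity persists for the cyclic covers $f_m$ of $f$ that are totally ramified over a point of $f^{-1}U$. So none of the $f_m$ lifts to $Y'$.

Since $H_2(Y,\BZ)$ has rank one, there are arbitrarily large $m$ for which $f_m$ has the class of a multiple cover of $\pi(C)$. By (ii), the general free map of this class then lifts to $Y'$. As $\pi$ is finite over $U$, so does its specialization $f_m$. This is a contradiction. \qed

\ssec{Hodge structures}

Over a finite field, Manin's conjecture predicts that the number of curves, divided by $q$ to the power of the dimension, tends to a limit. Here is the analogue for the Hodge--Deligne polynomial $E$.

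\begin{cor}\label{c:hodge}
Suppose that $Y$ satisfies the conditions of Theorem \ref{t:main}. For each $i$, the mixed Hodge structure $H^i(M_\beta,\mathbb Q)$ is independent of $\beta$ in large degree. Consequently $(uv)^{-\dim M_\beta}E(M_\beta;u,v)$ converges in $\BZ[[u^{-1},v^{-1}]]$ as the degree of $\beta$ tends to infinity.
\end{cor}

\begin{proof}
The family of maps from $C_t$ that defines $\sigma$ is algebraic and smooth over the complex $t$-line. The class $\sigma^*\alpha$ is the restriction to $M_\beta$ of the residue of $d\log t\cup\alpha$ along $t=0$. So $\sigma^*$ is a morphism of mixed Hodge structures.

By (iii), every class of large degree contains a free curve. Hence the classes of finitely many components $\Sigma$ generate $H_2(Y,\BZ)$. Applying Theorem \ref{t:stab} to each of them gives the first assertion. The second follows from Poincar\'e duality, because $H^i$ of a smooth variety has weights at least $i$.
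\end{proof}

\begin{thebibliography}{BHMM}

\bibitem[BLRT]{BLRT} R.~Beheshti, B.~Lehmann, E.~Riedl and S.~Tanimoto, {\it Moduli spaces of rational curves on Fano threefolds}, arXiv:2010.06795.

\bibitem[Be]{Be} D.~Beraldo, {\it Stability for holomorphic spheres in rationally connected varieties}, arXiv:2612.51002.

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, {\it Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. {\bf 23} (2010).

\bibitem[BHMM]{BHMM} C.~Boyer, J.~Hurtubise, B.~Mann and R.~Milgram, {\it The topology of the space of rational maps into generalized flag manifolds}, Acta Math. {\bf 173} (1994).

\bibitem[BS]{BS} T.~Browning and W.~Sawin, {\it A geometric version of the circle method}, Ann. of Math. {\bf 191} (2020).

\bibitem[CP]{CP} F.~Campana and M.~P\u aun, {\it Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES {\bf 129} (2019).

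\bibitem[CJS]{CJS} R.~Cohen, J.~Jones and G.~Segal, {\it Stability for holomorphic spheres and Morse theory}, Contemp. Math. {\bf 258} (2000).

\bibitem[DLTT]{DLTT} R.~Das, B.~Lehmann, S.~Tanimoto and P.~Tosteson, {\it Homological stability and Manin's conjecture}, preprint (2025).

\bibitem[Dr]{Dr} V.~Drinfeld, {\it On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem[DGX]{DGX} Y.-H.~Du, B.~Guo and S.-Y.~Xie, {\it Algebraic approximation and Oka maps for rationally connected fibrations}, arXiv:2609.11883.

\bibitem[Ga]{Ga} D.~Gaitsgory, {\it Contractibility of the space of rational maps}, arXiv:1108.1741.

\bibitem[Go]{Go} A.~Gournay, {\it A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. {\bf 22} (2012).

\bibitem[Gu]{Gu} M.~Guest, {\it The topology of the space of rational curves on a toric variety}, Acta Math. {\bf 174} (1995).

\bibitem[HL]{HL} J.~Han and Z.~Li, {\it On Fujita's conjecture for pseudo-effective thresholds}, arXiv:1705.08862.

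\bibitem[JO]{JO} E.~Jovinelly and F.~Okamura, {\it Rational curves on coindex 3 Fano varieties}, arXiv:2409.00834.

\bibitem[Ko1]{Ko1} J.~Koll\'ar, {\it Rational curves on algebraic varieties}, Springer (1996).

\bibitem[Ko2]{Ko2} J.~Koll\'ar, {\it Fundamental groups of rationally connected varieties}, Michigan Math. J. {\bf 48} (2000).

\bibitem[LRT]{LRT} B.~Lehmann, E.~Riedl and S.~Tanimoto, {\it Non-free sections of Fano fibrations}, preprint (2023).

\bibitem[LT]{LT} B.~Lehmann and S.~Tanimoto, {\it Geometric Manin's conjecture and rational curves}, Compos. Math. {\bf 155} (2019).

\bibitem[Ok]{Ok} F.~Okamura, {\it The irreducibility of the spaces of rational curves on del Pezzo manifolds}, arXiv:2210.08924.

\bibitem[RY]{RY} E.~Riedl and D.~Yang, {\it Kontsevich spaces of rational curves on Fano hypersurfaces}, J. Reine Angew. Math. {\bf 748} (2019).

\bibitem[RRS]{RRS} J.~Robbin, Y.~Ruan and D.~Salamon, {\it The moduli space of regular stable maps}, Math. Z. {\bf 259} (2008).

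\bibitem[Se]{Se} G.~Segal, {\it The topology of spaces of rational functions}, Acta Math. {\bf 143} (1979).

\bibitem[Ta]{Ta} S.~Tanimoto, {\it Homological sieve and Manin's conjecture}, arXiv:2605.09896.

\bibitem[Xu]{Xu} Z.~Xu, {\it Free rational curves on singular Fano varieties}, arXiv:2611.30137.

\end{thebibliography}
\end{document}
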